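# Chaos and unbounded Arnold diffusion in the elliptic restricted three-body problem, for all masses and all eccentricities

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every mass ratio and every eccentricity in (0,1), the planar elliptic restricted three-body problem has exponentially many collision-free periodic orbits, positive topological entropy, and every combination of past and future final motions. It also has orbits whose angular momentum tends to infinity.

## 1. Introduction

A massless body attracted by finitely many periodically moving masses obeys

$$\ddot q=-\sum_k m_k\frac{q-c_k(t)}{|q-c_k(t)|^3},\qquad q\in\mathbb C. \tag{1}$$

Here $m_k>0$, $\sum m_k=1$, and the $c_k$ are smooth and $2\pi$-periodic. The *elliptic restricted three-body problem* with mass ratio $\mu$ and eccentricity $e_0$ is the case $m_1=1-\mu$, $m_2=\mu$, $c_1=-\mu c$, $c_2=(1-\mu)c$, where

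$$c=\cos v-e_0+i\sqrt{1-e_0^2}\,\sin v,\qquad t=v-e_0\sin v .$$

As $t\to+\infty$ or $t\to-\infty$, a solution is called:

- *hyperbolic* if $|q|\to\infty$ with positive limiting speed;
- *parabolic* if $|q|\to\infty$ with zero limiting speed;
- *bounded* if $\limsup|q|<\infty$;
- *oscillatory* if $\liminf|q|<\limsup|q|=\infty$.

### Known results

Frauenfelder and Weber [FW] are building a Floer theory to obtain the global picture of periodic orbits of this problem when, as for Mars, the eccentricity cannot be neglected. They provide the variational setting and the Fredholm theory.

For arbitrary $\mu$ and $e_0$, Zhao [Z] found infinitely many periodic orbits, possibly with collisions; see [BOV] for the forced Kepler problem. Chen and Yu [CY] obtained hyperbolic, parabolic and symmetric periodic solutions by minimization.

To my knowledge, all proofs of chaos or diffusion in this problem need a small parameter. The best results for general masses are these.

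- Guardia, Martín and Seara [GMS], extending [LS], proved chaos and oscillatory motion for all $\mu$ when $e_0=0$.
- Guardia, Martín, Sabbagh and Seara [GMSS] obtained oscillatory orbits for all $\mu$ and sufficiently small $e_0$.
- Guardia, Paradela and Seara [GPS], extending [DKRS], proved Arnold diffusion for $\mu\ne\frac12$ and sufficiently small $e_0$. The angular momentum $G=q\wedge\dot q$ drifts across a bounded interval $[G_*,e_0^{-1/3}]$.

### New results

**Theorem 1.** *Let $0<\mu<1$, $0<e_0<1$ and $R_0>0$. In the region $|q|>R_0$, the elliptic restricted three-body problem has the following properties.*

*(a) There is $\epsilon>0$ such that, for every large integer $k$, there are at least $e^{\epsilon k}$ collision-free solutions of period $2\pi k$.*

*(b) The time-$2\pi$ map has a compact invariant set of positive topological entropy.*

*(c) All sixteen combinations of past and future final motions occur.*

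*(d) There is a solution with $G(t)\to+\infty$ as $t\to+\infty$.*

Unbounded drift as in (d) appears to be new for every value of the parameters. Theorem 1 follows from a general criterion.

**Theorem 2.** *Conclusions (a)–(d) hold for equation (1) whenever the entire function*

$$F(w)=\sum_k m_k\int_0^{2\pi}e^{w c_k(t)-it}\,dt$$

*is not identically zero and has infinitely many zeros.*

*Proof that Theorem 2 implies Theorem 1.* More generally, let $c_k=z_kc$, where the $z_k$ are at least two distinct numbers with $\sum m_kz_k=0$. Then $F(w)=\sum m_k\Phi(z_kw)$, where $\Phi(w)=\int_0^{2\pi}e^{wc-it}dt$. Integrate in $v$, and shift the contour to $v=x+i\beta$ with $\beta>0$ and $\cosh\beta=1/e_0$. This gives

$$\Phi(w)=\int_0^{2\pi}e^{e_0w(\cos x-1)}\,e^{-it(v)}(1-e_0\cos v)\,dx .$$

So $\Phi$ is bounded for $\operatorname{Re}w\ge0$. At $x=\pi$ we have $1-e_0\cos v=2$. Laplace's method therefore gives $|\Phi|\asymp|w|^{-1/2}e^{2e_0|\operatorname{Re}w|}$ along each ray in $\operatorname{Re}w<0$.

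Choose $w_1$ so that the numbers $\operatorname{Re}(z_kw_1)$ are distinct. They take both signs, so $F$ grows exponentially in both directions of $\mathbb Rw_1$. A function of exponential type with finitely many zeros is a polynomial times an exponential, and cannot do this. ∎

This also covers any number of primaries in planar elliptic homographic motion.

Another example is a single mass at $c_1=Ae^{it}+Be^{-it}$ with $AB\neq0$. Here $F$ is odd and is not a polynomial, so Theorem 2 applies. In the variable $q-c_1$ this is the twisted Zeeman system of [FW] with vector potential $\dot c_1(t)$. Their functional for period $2\pi k$ thus has exponentially many non-collisional critical points. We do not construct the Floer homology itself.

### Method

The manifolds of forward and backward parabolic orbits split by roughly $e^{-G^3/3}$. When $e_0G$ is large, the Melnikov integral is not known to dominate, and we do not compute the splitting.

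Instead we make the direction of the pericentre complex. There a limiting problem can be solved explicitly, and it produces $F$. A monotonicity formula for a Cauchy–Riemann equation turns this into a lower bound (§5). Potential theory carries the bound to all real directions outside a tiny exceptional set (§6). The constructions of orbits (§§8–9) tolerate that set.

Using real time with a complex phase follows Angenent [A]. The monotonicity formula is of Agmon–Nirenberg type [AN]. Coding by return times goes back to Sitnikov, Alekseev and Moser [M]. Alternating two scattering maps is the mechanism of [DKRS, GPS]. Apart from textbook facts, the proof uses only Neishtadt's theorem, stated in §6.

## 2. Coordinates

Translate the origin so that $\sum m_kc_k(t)$ has mean zero. This only multiplies $F$ by an exponential. Let $C_0(t)$ be the primitive of $\sum m_kc_k$ with mean zero. For large $g$ put

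$$\omega=g^3,\quad \varepsilon=g^{-2},\quad T=2\pi/\omega,\quad \delta=e^{-\omega/3},\quad \Lambda=\exp(\omega^{9/10}),\quad \rho=\tfrac1{100}.$$

Constants $C,c>0$ are independent of $g$, and $o(1)$ refers to $g\to\infty$. We write $O^*(b)$ for a quantity bounded by $\Lambda^Cb$. Note that $\Lambda^C$ is smaller than every fixed negative power of $\delta$. Cauchy estimates are applied on slightly smaller domains without comment. **Time is always real.**

Set $q=g^2Q$, $t=\omega s$ and $r=|Q|$. A prime denotes $d/ds$. The potential is $U=\sum m_k|Q-\varepsilon c_k(\omega s)|^{-1}$. Its dipole term is $\partial_s\Psi$, where

$$\Psi=\omega^{-1}\varepsilon\,\langle C_0(\omega s),Q\rangle r^{-3}.$$

With the momentum $P=Q'-\nabla\Psi$, the Hamiltonian is $E-R$, where

$$E=\tfrac12|P|^2-\frac1r,\qquad R=U-\frac1r-\partial_s\Psi-\langle P,\nabla\Psi\rangle-\tfrac12|\nabla\Psi|^2 .$$

Complexify by replacing $\bar Q,\bar P$ with independent variables $\tilde Q,\tilde P$. Then

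$$U=r^{-1}\sum m_k(1-\varepsilon c_k/Q)^{-1/2}(1-\varepsilon\bar c_k/\tilde Q)^{-1/2}.$$

Introduce coordinates $(\ell,\alpha,I,E)$ by setting $u=I+i\ell$, $\tilde u=I-i\ell$, $r=u\tilde u/2$, $h=rE$, $\nu=\sqrt{1+h}$ and

$$Q=\tfrac12e^{i\alpha}u^2,\quad \tilde Q=\tfrac12e^{-i\alpha}\tilde u^2,\quad P=\frac{2i\nu e^{i\alpha}}{\tilde u},\quad \tilde P=-\frac{2i\nu e^{-i\alpha}}{u}.$$

A direct computation gives $Q\wedge P=\nu I$ and $\langle P,dQ\rangle=\nu(2\,d\ell+I\,d\alpha)$. Put

$$p=(\alpha,I),\qquad \sigma=\tfrac12\left(I^2\ell+\tfrac13\ell^3\right),\qquad \zeta=\sigma-\tfrac i3I^3=-\tfrac i{12}u^2(u+3\tilde u).$$

The Kepler parabolas are given by $E=0$, $p$ constant and $\sigma'=1$. They have complex collisions at $\zeta=0$ and $\zeta=-2iI^3/3$.

We use $(\zeta,p,E)$ as coordinates on the region

$$|I-1|<5\rho,\qquad |h|<\tfrac12,\qquad -0.55<\operatorname{Im}\zeta<\min(|\zeta|/2,1),$$

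taking the branch of $\ell$ that is real for real $\sigma$ and $I$. Write $x=|\zeta|$. For $x\le1$ we have $|u|\asymp x^{1/2}$ and $|\tilde u|\asymp1$. For $x\ge1$ both are $\asymp x^{1/3}$. Hence $|r|\asymp\mathsf r(x):=\max(x^{1/2},x^{2/3})$.

The relative size of the perturbation is measured by the decreasing function

$$N(x)=\Big(\frac{\varepsilon|e^{-i\alpha}|+\omega^{-1}}{x}+\varepsilon|e^{i\alpha}|\Big)^2\quad(x\le1),\qquad N(x)=N(1)x^{-4/3}\quad(x\ge1).$$

**Lemma 3.** *Where $N$ is small, we have $|R|\le CN/|r|$ and*

$$|\zeta'-1|\le C(|h|+N),\qquad |p'|\le C\,\frac{|h|+N(1+x)^{1/3}}{x},$$

$$|E'|\le\frac{CN}{x|r|},\qquad \Big|\ell'-\frac1r\Big|\le C\,\frac{(|h|+N)(1+x)^{1/3}}x .$$

*Proof.* The quantities $\varepsilon/Q$, $\varepsilon/\tilde Q$ and $1/(\omega x)$ are $O(N^{1/2})$, while $P/Q$ and $\tilde P/\tilde Q$ are $O(1/x)$. So each of $U-1/r-\partial_s\Psi$ and $\langle P,\nabla\Psi\rangle$ is $O(N/|r|)$, and $|\nabla\Psi|^2=O(N^2/|r|)$. These bounds persist if each of $Q,\tilde Q,P,\tilde P$ varies by ten percent.

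On a parabola, the logarithmic derivatives of these four variables are

$$\frac{4i}{u^2\tilde u},\quad-\frac{4i}{u\tilde u^2},\quad\frac{2i}{u\tilde u^2},\quad-\frac{2i}{u^2\tilde u}.$$

All four are $O(1/x)$. For a general Kepler orbit they are multiplied by $\nu^{\pm1}$. By Cauchy's estimate, $R$ changes them by $O(N/x)$. This bounds $E'$.

The functions $\alpha,\log u,\log\tilde u$ are affine in $\log Q,\log\tilde Q,\log(P/\tilde P)$. So their derivatives differ from the parabolic values by $O((|h|+N)/x)$. This bounds $\alpha'$, $\zeta'-1$ and $\ell'-1/r$.

In the same way, $R$ contributes $O(N(1+x)^{1/3}/x)$ to $I'$. The Kepler flow preserves $\nu I$ and $E$, so it contributes $O(hr'/r)=O(|h|/x)$. ∎

## 3. Parabolic half-orbits

In order to glue half-orbits, we add a friction term $-\kappa\chi(\sigma)$ to the equation for $E$. Here $\chi(\sigma)=\pi^{-1/2}e^{-\sigma^2}$ and $\kappa\in\mathbb C$. The true system has $\kappa=0$. Put

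$$N_\kappa=N+|\kappa|\min(1,x^{-4/3}),\qquad \mathcal Z^\pm=\{-\tfrac12<\operatorname{Im}\zeta<0,\ \pm\operatorname{Re}\zeta>\operatorname{Im}\zeta\}.$$

**Lemma 4.** *Consider a base point $(s_0,\zeta_0,p_0)$ with $\zeta_0\in\mathcal Z^\pm$ and $|I_0-1|<4\rho$. Let $d_0=\min(|\zeta_0|,1)$, and suppose that*

$$\eta=N_\kappa(d_0)+\int_{d_0}^1N_\kappa(x)\frac{dx}x$$

*is small. Then there is a unique solution on $\pm(s-s_0)\ge0$ starting over this point such that, with $x=|\zeta_0|+|s-s_0|$,*

$$|h|\le CN_\kappa(x),\qquad|p-p_0|\le C\eta,\qquad|\zeta-\zeta_0-(s-s_0)|\le C\eta\min(x,1).$$

*Uniqueness persists if $C$ is multiplied by a fixed factor. The solution is holomorphic in $(\zeta_0,p_0,\kappa)$, and it is real when $\sigma_0,p_0,\kappa$ are real.*

*Proof.* Note that $|\zeta_0+s-s_0|\asymp x$. Consider the ball of continuous complex functions defined by

$$|\zeta-\zeta_0-(s-s_0)|<c\min(x,1),\qquad|p-p_0|<c,\qquad|E|<\eta^{-1/2}N_\kappa/\mathsf r .$$

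Define a map on it by integrating the equations for $\zeta$ and $p$ from $s_0$, and the equation for $E$ from $\pm\infty$. We have

$$\int_x^\infty\frac{N_\kappa}{x\,\mathsf r}\le C\frac{N_\kappa(x)}{\mathsf r(x)},\qquad \int_{|\zeta_0|}^\infty\frac{N_\kappa(1+x)^{1/3}}x\le C\eta,\qquad\int_{|\zeta_0|}^xN_\kappa\le C\eta\min(x,1).$$

By Lemma 3, this holomorphic map sends the ball into the same ball shrunk by the factor $C\eta^{1/2}$. By Cauchy's estimate it is a contraction on the half ball. The fixed point satisfies the stated bound on $h$, and the other two bounds follow. ∎

Let $E^\pm(s_0,\zeta_0,p_0)$ be the initial value of $E$. Let $p^\pm=(\alpha^\pm,I^\pm)$ be the limit of $p$ at $\pm\infty$. By uniqueness these functions are $T$-periodic in $s_0$. The graphs $E=E^\pm$ are locally invariant, hence smooth in $s_0$, and $p^\pm$ is constant along their orbits.

**Unless friction is mentioned, $E^\pm$ and $p^\pm$ refer to $\kappa=0$.** Put

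$$\mathcal E^\pm=E-E^\pm,\qquad\Delta=E^--E^+=\mathcal E^+-\mathcal E^- .$$

Write the true system as $(\zeta,p)'=\mathcal V(E)$, $E'=\mathcal W(E)$, suppressing the other arguments. By invariance of the graphs, along any solution with $|h|<\frac14$,

$$(\mathcal E^\pm)'=\mathcal W(E)-\mathcal W(E^\pm)-\nabla E^\pm\cdot\big(\mathcal V(E)-\mathcal V(E^\pm)\big)=\beta\,\mathcal E^\pm, \tag{2}$$

$$(p^\pm)'=\nabla p^\pm\cdot\big(\mathcal V(E)-\mathcal V(E^\pm)\big). \tag{3}$$

Apply Cauchy estimates with radii comparable to $1/|r|$ in $E$, to $\min(x,1)$ in $\zeta$, and to $1$ in $p$. They give $|\beta|\le CN/\min(x,1)$. We use this bound only at real points and for $\zeta\in-i(0,\frac25]$, where these discs fit in the domain.

## 4. A generating function

We work in two cases:

(i) $|\operatorname{Im}\alpha|<\log g+2$ and $d=\omega^{-1/6}$;

(ii) $-\log g-2<\operatorname{Im}\alpha<5$ and $d=\omega^{-3/8}$.

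In both cases $N(d)d^{-1/2}\le Cd\,\omega^{-1/48}$, even if the strip is widened by $1$.

**Gluing.** Let $\zeta_0\in\mathcal Z^+\cap\mathcal Z^-$ with $|\zeta_0|\ge d$, and let $|\kappa|\le\kappa_0=d\,\omega^{-1/100}$. Then $\eta=o(d)$. Since $\int\chi=1$, integrating $E'$ over both half-lines shows that, with friction,

$$E^--E^+=-\kappa+O\big(\eta|\kappa|+N(d)d^{-1/2}\big)=-\kappa+o(\kappa_0).$$

So the $\kappa$-derivative of this difference is $-1+o(1)$ on the half disc. There it has a unique zero $\kappa$, holomorphic in the base point, and

$$\Delta=(1+o(1))\,\kappa \tag{4}$$

with a holomorphic factor. For this $\kappa$ the two halves form one solution on $\mathbb R$, which we call the *glued orbit*. It is a true solution exactly when $\Delta=0$.

Label the glued orbit by

$$\phi=\lim_{s\to-\infty}(s-\sigma),\qquad\alpha=\alpha(-\infty),\qquad J=I(+\infty),$$

and put $\psi=\phi+iJ^3/3$. For $s_0=0$ we have $(\psi,\alpha,J)=(-\zeta_0,\alpha_0,I_0)+O(\eta)$. Since $\eta=o(d)$, this map has a holomorphic inverse on

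$$|\operatorname{Re}\psi|<d,\qquad 3d<\operatorname{Im}\psi<\tfrac25,\qquad|J-1|<3\rho .$$

Translating an orbit by $T\ll d$ changes $\phi$ by $T$ and preserves $\alpha,J,\kappa$. By uniqueness, the family extends periodically to all values of $\operatorname{Re}\psi$.

**The action.** Let $\mathcal L=\langle P,Q'\rangle-E+R$. Along the glued orbit put

$$S(\phi,\alpha,J)=\int_{\mathbb R}\big(\mathcal L-2\ell'-J\alpha'\big)\,ds .$$

The integrand equals

$$R-(\nu-1)^2/r+2(\nu-1)(\ell'-1/r)+(\nu I-J)\alpha' .$$

By Lemmas 3 and 4, $S$ is holomorphic, bounded and $T$-periodic in $\phi$. It is real for real arguments, and

$$S=\int R\,ds+O(\eta^2). \tag{5}$$

Take differentials with respect to the labels, at fixed $s$. Cartan's formula gives

$$\partial_s\big(\langle P,dQ\rangle-2\,d\ell\big)=d(\mathcal L-2\ell')-\kappa\,\chi(\sigma)\frac r{2\nu}\big(2\,d\ell+I\,d\alpha(s)\big).$$

The form on the left tends to $I\,d\alpha(s)$ at both ends, because $(\nu-1)\,d\ell=O(1/|s|)$. Integrating, we obtain

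$$dS=\big(J-I(-\infty)\big)\,d\alpha-\big(\alpha(+\infty)-\alpha\big)\,dJ+\kappa\,\vartheta, \tag{6}$$

where $\vartheta=\int\chi(\sigma)\frac r{2\nu}(2\,d\ell+I\,d\alpha(s))\,ds$.

Now let $\frac1{10}\le\operatorname{Im}\psi\le\frac38$, a range that contains the real values of $\phi$. Along the orbit, $\sigma=s-\phi+O(\eta)$ and $p=(\alpha,J)+O(\eta)$. Cauchy estimates show that $\vartheta$ is bounded and $\vartheta(\partial_\phi)=-1+o(1)$. Hence

$$\Delta=-(1+o(1))\,\partial_\phi S, \tag{7}$$

again with a holomorphic factor. In this range Lemma 4 holds for $\kappa$ in a fixed disc. So the limits $p(\pm\infty)$ of the glued orbit differ from $p^\pm$ by $O(\kappa)$.

**Fourier coefficients.** Write $S=\sum_jS_j(\alpha,J)e^{ij\omega\phi}$. Letting $\operatorname{Im}\psi\downarrow3d$ gives

$$|S_j|\le C\big(e^{3\omega d}\,|e^{-\omega J^3/3}|\big)^{|j|} \tag{8}$$

for $j>0$. In case (i), reality gives (8) for $j<0$ as well.

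To compute $S_0$, take $\phi$ real and put $\epsilon=\varepsilon e^{|\operatorname{Im}\alpha|}$. Then $\kappa$ and $\eta$ are $O(\epsilon^2)$. In (5) we may therefore integrate along the parabola with the same labels, with error $O(\epsilon^4)$.

Averaging over $\phi$ removes $\langle P,\nabla\Psi\rangle$, and $|\nabla\Psi|^2$ contributes $O(\epsilon^4)$. What remains is the multipole series, with terms proportional to

$$\varepsilon^{j+k}\int Q^{-j}\tilde Q^{-k}\,d\ell,\qquad j+k\ge2 .$$

The terms with $jk=0$ vanish by Cauchy's theorem. Evaluating the term $j=k=1$ and bounding the rest gives

$$S_0=c_*\varepsilon^2J^{-3}+O(\varepsilon^2\epsilon+\epsilon^4),\qquad c_*=\frac14\sum m_k\int_0^{2\pi}|c_k|^2dt . \tag{9}$$

Here $c_*>0$, since $F\not\equiv0$. In particular $S_0=O(\varepsilon^2)$ throughout case (i).

Define the exact symplectic map $\Sigma_0:(\alpha,I)\mapsto(\alpha_1,J)$ by

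$$J=I+\partial_\alpha S_0(\alpha,J),\qquad\alpha_1=\alpha-\partial_JS_0(\alpha,J).$$

Write $J_0(p)=I+O(\varepsilon^2)$ for its second component. We normalize the first harmonic in two ways:

$$f(p)=S_1(\alpha,J_0(p))\,e^{\omega I^3/3},\qquad a(p)=S_1(\alpha,J_0(p))/\delta .$$

By (8), for $|\operatorname{Im}\alpha|<\log g$ and $|I-1|<2\rho$,

$$|f|\le e^{4\omega^{5/6}},\qquad\text{and}\qquad|f|\le e^{4\omega^{5/8}}\ \text{ if }\operatorname{Im}\alpha<3. \tag{10}$$

## 5. A lower bound at complex angles

Put $w(p)=gIe^{-i\alpha}$.

**Proposition 5.** *Let $\mathcal K\subset\{|w|\ge10\}$ be a compact set on which $F\ne0$, and let $g$ be large. If $|I_*-1|\le\rho$ and $w(p_*)\in\mathcal K$, then*

$$|f(p_*)|\ge e^{-\omega^{1/2}}.$$

*Along any loop of such points $p_*\in\mathbb C^2$, the functions $f$ and $F\circ w$ have the same winding number.*

*Proof.* Fix a large $Y_0$, and then take $g$ large. The constants $C$ and those in $O(1/Y_0)$ do not depend on $Y_0$. Put $Y=i\omega\zeta$. For $\zeta\in\mathcal Z^+\cap\mathcal Z^-$ with $|Y|>Y_0/2$, we have

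$$N\le C(|Y|^{-2}+\omega^{-2/3}),\qquad\eta\le CY_0^{-2}.$$

Solve $p^-(s,\zeta,p)=p_*$ for $p=p_*+O(\eta)$, and let $D(t,Y)$ be the value of $\Delta$ at the resulting base point. The function $D$ is smooth, $2\pi$-periodic in $t$ and holomorphic in $Y$.

These base points, lifted to $E=E^-$, form an invariant set on which $D=\mathcal E^+$. So (2) gives

$$\partial_sD+\zeta'\,\partial_\zeta D=\beta D,\qquad\zeta'=1+O(N). \tag{11}$$

Let $A=-i\partial_t$. On the cylinder $Y_0\le Y\le\omega/6$, equation (11) reads

$$\partial_YD=-AD+\mathcal R,\qquad|\mathcal R|\le C(Y^{-2}+\omega^{-2/3})(|AD|+|D|). \tag{12}$$

**Step 1: the end $Y=Y_0$.** We claim that for complex $Y$ with $|Y-Y_0|\le1$,

$$D=-i\Big(\frac\omega{2\pi I_*}\Big)^{1/2}F(w(p_*))\,e^{it-Y}\,\big(1+O(1/Y_0)\big). \tag{13}$$

Fix such a base point at time $t_0$, with $(\alpha,I)=p_*+O(Y_0^{-2})$ and $w=w(\alpha,I)$. At this point $u\sim(2Y/\omega I)^{1/2}$ and $\tilde u\sim2I$. Let $\nu^\pm=1+O(Y_0^{-2})$ be the initial values of $\nu$ on the two half-orbits.

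Keeping $\alpha$ and $I$ frozen, put

$$X=\omega Ie^{-i\alpha}Q,\qquad V=ie^{i\alpha}(2\omega I)^{-1/2}\,\tilde Q'$$

along these half-orbits. While $|t-t_0|$ is bounded, $e^{-i\alpha}Q''$ and $e^{i\alpha}\tilde Q'$ are $O(\omega^{1/2})$, and $|s-s_0|=O(1/\omega)$. Hence

$$X=Y+i\nu^\pm(t-t_0)+o(1),\qquad e^{i\alpha}\tilde Q=2I^2+o(1).$$

Newton's equation $\tilde Q''=2\partial_QU$ becomes

$$\frac{dV}{dt}=-\frac i2\sum m_k(X-wc_k(t))^{-3/2}+o(1).$$

By Lemma 4, $dV/dt=O((Y_0+|t-t_0|)^{-3/2})$ for $|t-t_0|\le\omega$, and $V=O(\omega^{-1/2})$ when $|t-t_0|=\omega$. Dominated convergence gives

$$\nu^\pm Y^{-1/2}+V_0=M^\pm(\nu^\pm)+o(1),$$

$$M^\pm(\nu)=\frac i2\int_{t_0}^{\pm\infty}\sum m_k\big(Y+i\nu(t-t_0)-wc_k(t)\big)^{-3/2}dt .$$

Here $V_0$ is the contribution of $\nabla\Psi$, which is the same for both signs.

For $|\nu-1|\le\frac14$ we have $M^+(\nu)=Y^{-1/2}(\nu^{-1}+O(1/Y_0))$, and this estimate may be differentiated in $\nu$. Subtracting the two equations therefore gives

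$$2(\nu^--\nu^+)Y^{-1/2}\big(1+O(1/Y_0)\big)=(M^--M^+)(\nu^-)+o(1).$$

For $\operatorname{Re}z>0$, Poisson summation gives

$$\sum_{j\in\mathbb Z}(z+2\pi ij)^{-3/2}=\frac2{\sqrt\pi}\sum_{l\ge1}l^{1/2}e^{-lz}.$$

Consequently

$$(M^--M^+)(\nu)=-\frac{i}{\sqrt\pi\,\nu^{3/2}}\sum_{l\ge1}l^{1/2}e^{l(it_0-Y/\nu)}\sum_km_k\int_0^{2\pi}e^{l(wc_k(t)/\nu-it)}dt .$$

At $\nu=\nu^-$ the term $l=1$ dominates, and $Y/\nu=Y+O(1/Y_0)$. Finally $D=((\nu^-)^2-(\nu^+)^2)/r$ with $r\sim(2IY/\omega)^{1/2}$. This proves (13).

**Step 2: monotonicity.** Use the $L^2$ norm in $t$, and put

$$\lambda=1+Y^{-1}+\omega^{-1/2},\qquad\mathcal N=(\lambda-A)D,\qquad\mathcal Q(Y)=\langle\mathcal N,D\rangle .$$

The operator $A$ has spectrum $\mathbb Z$, so $\|\mathcal N\|\ge(\lambda-1)\|D\|$. With (12) this gives $\|\mathcal R\|\le\frac12\|\mathcal N\|$. Therefore

$$\frac{d\mathcal Q}{dY}+2\lambda\mathcal Q=2\|\mathcal N\|^2+2\operatorname{Re}\langle\mathcal N,\mathcal R\rangle-Y^{-2}\|D\|^2\ge0 .$$

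At $Y=Y_0$, formula (13), Cauchy's estimate and (12) give $\|(A-1)D\|\le C\|D\|/Y_0$. The function $(A-1)D$ is orthogonal to $e^{it}$. So (13) also gives $|\langle(A-1)D,D\rangle|\le C\|D\|^2/Y_0^2$.

Thus $\mathcal Q(Y_0)\ge\|D\|^2/(2Y_0)\ge1$. Integrating the differential inequality,

$$\mathcal Q(\omega/6)\ge\omega^{-2}\exp\big(-\omega/3-\omega^{1/2}/3\big).$$

By (12) and Cauchy's estimate, it follows that

$$\sup_{t,\ |Y-\omega/6|\le1}|D|\ge\exp\big(-\omega/6-\omega^{1/2}/2\big). \tag{14}$$

**Step 3: the end $Y=\omega/6$.** For $|Y-\omega/6|\le1$ we have $\eta=O(\omega^{-2/3})$. The glued orbit through the base point therefore has

$$\psi_*:=\phi+iI_*^3/3=s-\zeta+O(\omega^{-2/3}).$$

By (8), the first harmonic of $S$ is $O^*(e^{-\omega/6})$ here. The other nonconstant harmonics sum to $O^*(e^{-\omega/3})$. By (4), (6) and (7), $(\alpha,J)=(\alpha_*,J_0(p_*))+O^*(e^{-\omega/6})$. Hence

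$$D=-(1+o(1))\,i\omega f(p_*)\,e^{i\omega\psi_*}+O^*(e^{-\omega/3}), \tag{15}$$

where $|e^{i\omega\psi_*}|=\exp(-\omega/6+O(\omega^{1/3}))$. Comparison with (14) proves the lower bound for $f$. It also shows that the additive error in (15) is negligible.

**Step 4: winding numbers.** By (13) and (15), $D$ has winding number one in $t$ at both ends of the cylinder. We show that it has no zeros in between.

Near a zero $(s_0,\zeta_0)$, equation (11) shows that $D(s,\zeta)$ is a nonvanishing multiple of $D(s_0,\Phi_s(\zeta))$. Here $\Phi_s$ is the flow of $\zeta$ from time $s$ to time $s_0$.

At the zero, $\partial_s\Phi=-1+O(N)$ and $\partial_Y\Phi=-i/\omega$. So $(s,Y)\mapsto\Phi$ is a local diffeomorphism, with the same orientation at every zero. The function $D(s_0,\cdot)$ is holomorphic and not identically zero. Hence the zeros on the cylinder are isolated, and their indices are nonzero and of one sign. The indices sum to zero, so there are no zeros.

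As $p_*$ runs around a loop, the winding number of $D(0,Y)$ is therefore independent of $Y$. Comparing (13) with (15) finishes the proof. ∎

## 6. Real angles

We use the following form of Neishtadt's theorem [N]. See [BG, GV] for proofs with explicit local bounds.

**Neishtadt's theorem.** *Let $S_0$ be real-analytic and $2\pi$-periodic in $\alpha$. Suppose it is holomorphic and bounded by a small $\epsilon$ on $\{|\operatorname{Im}\alpha|<L+2,\ |J-1|<3\rho\}$. Then on $\{|\operatorname{Im}\alpha|<L,\ |I-1|<2\rho\}$ the map $\Sigma_0$ is within $Ce^{-c/\epsilon}$ of the time-one map of a real, holomorphic, periodic Hamiltonian $K=-S_0+O(\epsilon^2)$.*

The constants do not depend on $L$, since $K$ is given by local formulas and is bounded by Cauchy estimates.

We apply this with $L=\log g$ and $\epsilon\asymp\varepsilon^2=\omega^{-4/3}$. By (9), $K$ has action-angle variables $(\theta,y)=(\alpha,I)+O(\varepsilon)$ on $|\operatorname{Im}\theta|<2$, $|y-1|<\rho$. In these variables

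$$\Sigma_0(\theta,y)=(\theta+\Omega(y),y)+O\big(e^{-c\omega^{4/3}}\big),\qquad\Omega\asymp-\Omega_y\asymp\omega^{-4/3}. \tag{16}$$

**Lemma 6.** *Let $\varphi$ be holomorphic and $2\pi$-periodic on a horizontal strip of width $L$, and let $M\ge1$. Suppose $|\varphi|\le e^M$ everywhere, and $|\varphi|\ge e^{-M}$ at some point at distance at least $1$ from the boundary.*

*Take any horizontal line at distance at least $1$ from the boundary, and any $0<\tau<\frac12$. Within distance $\frac12$ of this line we have $|\varphi|\ge\tau^{CLM}$, outside at most $CLM$ discs of radius $\tau$ per period.*

*Proof.* By the three-lines theorem, $M-\log\max_{\operatorname{Im}\alpha=b}|\varphi|$ is a nonnegative concave function of $b$. It is therefore at most $2LM$. So the given line contains a point where $|\varphi|\ge e^{-2LM}$.

Map the strip of width $2$ around the line conformally to the unit disc, sending this point to $0$. One period of the narrower strip lands in a fixed compact set. Jensen's formula bounds the number of zeros in a slightly larger disc by $CLM$.

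Divide by the Blaschke factors of these zeros. Harnack's inequality bounds the quotient below by $e^{-CLM}$. Each factor is at least $c\tau$ outside the excluded discs. ∎

**Proposition 7.** *Let $y$ be real with $|y-1|\le\omega^{-1/2}$. Regard $a$ as a function of $\theta\in\mathbb R/2\pi\mathbb Z$, and put $m=\max|a|$. Then:*

1. *$|a|\ge2/\Lambda$ outside at most $\omega^{0.63}$ intervals of length $\omega^{-3}$.*
2. *$\big|\partial_\theta|a|\big|\ge1/\Lambda$ outside at most $\omega^{0.9}$ intervals of length $\omega^{-3}$.*
3. *$|\partial_\theta^ja|\le C\omega^{0.63j}\,m$ for $j=1,2$.*

*Proof.* Fix a large constant $W$. On the strip $\mathbb A=\{|\operatorname{Im}\alpha|<\log(g/W)\}$, formula (9) gives

$$K=-c_*\varepsilon^2\big(I^{-3}+O(W^{-4})\big).$$

So the level curve with action $y$ extends to a holomorphic graph $I=\gamma(\alpha)=1+O(W^{-4})$ over $\mathbb A$. Put $\varphi_1(\alpha)=f(\alpha,\gamma(\alpha))$.

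By hypothesis, $F$ has a zero $w_0$ with $|w_0|>100W$. Take a small disc around $w_0$ with $F\ne0$ on its boundary. Along the graph, $\log w=\log g-i\alpha+O(W^{-4})$. Hence this disc is the conformal image of a region of $\mathbb A$ at distance more than $4$ from $\partial\mathbb A$.

By Proposition 5, $|\varphi_1|\ge e^{-\omega^{1/2}}$ on the boundary of this region, and **$\varphi_1$ has a zero $\alpha_0$ inside it.**

Apply Lemma 6 to $\varphi_1$ on $\mathbb A\cap\{\operatorname{Im}\alpha<3\}$, with $M=4\omega^{5/8}$ and $\tau=\omega^{-4}$. For $|\operatorname{Im}\alpha|\le2$ we have $|a/f|=e^{O(\omega^{1/2})}$ on the graph. This proves assertion 1, and shows that

$$m\ge\exp(-C\omega^{5/8}\log^2\omega).$$

By (10) and the three-lines theorem, $|a|\le2m$ for $|\operatorname{Im}\theta|\le\omega^{-0.63}$. Cauchy's estimate gives assertion 3.

For assertion 2, put

$$\varphi(\alpha)=\varphi_1(\alpha)\overline{\varphi_1(\bar\alpha)},\qquad\mathcal G=\varphi_\alpha-2\omega\gamma^2\gamma_\alpha\,\varphi .$$

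Along the real level curve, $\frac d{d\alpha}|a|^2=\mathcal G\,e^{-2\omega(\gamma^3-1)/3}$.

Apply Lemma 6 on all of $\mathbb A$ to both factors of $\varphi$, with $M=4\omega^{5/6}$. We obtain a circle around $\alpha_0$, of radius between $\frac14$ and $\frac12$, on which $|\varphi|\ge\exp(-C\omega^{5/6}\log^2\omega)$.

By the argument principle, the integral of $\mathcal G/\varphi$ over this circle is a nonzero integer multiple of $2\pi i$. So $|\mathcal G|\ge|\varphi|$ somewhere on the circle. Now apply Lemma 6 to $\mathcal G$, with $M=C\omega^{5/6}\log^2\omega$. Together with the upper bound for $|a|$, this gives assertion 2. ∎

### One passage through pericentre

Let $\Pi$ be the real section $\{\sigma=0,\ |I-1|<\rho,\ |E|<\rho\}$, with coordinates $(s,p,E)$. Attach to each point the phase $\xi=\omega\phi=\omega s+o(1)$ of its glued orbit. For $|y(p^-)-1|\le2\omega^{-1/2}$ we have

$$\mathcal E^+-\mathcal E^-=(2+o(1))\,\omega\delta\,\operatorname{Im}\big(a(p^-)e^{i\xi}\big)+O^*(\delta^2), \tag{17}$$

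$$p^+=\Sigma_0(p^-)+O^*(\delta), \tag{18}$$

$$y(p^+)-y(p^-)=2\delta\operatorname{Re}\big(\partial_\theta a(p^-)e^{i\xi}\big)+O(|\Delta|)+O^*(\delta^2). \tag{19}$$

Formula (17) follows from (7) and (8). For the other two, (6) says that $p^-$ is sent to $p^+$, up to $O(\kappa)$, by the map generated by $S$ with $\phi$ frozen. Expanding to first order in $S-S_0$, that map is

$$\Sigma_0\circ\Big(\mathrm{id}+(-\partial_I,\partial_\alpha)\,2\delta\operatorname{Re}(ae^{i\xi})\Big)+O^*(\delta^2). \tag{20}$$

Formula (20) has the same form in the symplectic coordinates $(\theta,y)$. Together with (16), it gives (18) and (19).

## 7. Long excursions

**Lemma 8.** *Let $\mathbf x\in\Pi$ have $|I-1|<\rho/2$. Put $\mathcal E=\mathcal E^+(\mathbf x)$ and assume $|\mathcal E|\le\omega^{-10}$.*

*If $\mathcal E=0$, the forward orbit is parabolic. If $\mathcal E>0$, it is hyperbolic.*

*If $\mathcal E<0$, it reaches a maximal distance $\asymp|\mathcal E|^{-1}$ and returns to $\Pi$ after a time $\asymp|\mathcal E|^{-3/2}$. The return point $\mathcal P\mathbf x$ depends continuously on $\mathbf x$, and*

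$$\mathcal E^-(\mathcal P\mathbf x)=\mathcal E\,(1+O(\varepsilon^2)),\qquad p^-(\mathcal P\mathbf x)=p^+(\mathbf x)+O(|\mathcal E|^{3/5}).$$

*Throughout this motion, $r\ge\frac14$ and $Q\wedge Q'$ varies by $O(\varepsilon^2)$. The analogous statements hold in backward time.*

*Proof.* The case $\mathcal E=0$ is Lemma 4. Otherwise put $r_1=|\mathcal E|^{-2/5}$.

*The outgoing leg, $r\le r_1$.* Here $N\asymp\varepsilon^2x^{-4/3}$ is integrable. So (2) gives $\mathcal E^+=\mathcal E(1+O(\varepsilon^2))$ as long as the coordinates are valid. Then $|h|\le C(N+|\mathcal E|r)$. By Lemma 3, $\sigma'=1+o(1)$ and $p$ varies by $O(\varepsilon^2)$. The coordinates therefore remain valid up to $r=r_1$.

Lemmas 3 and 4 give $p^+-p=O(1/x)$, and hence $\partial_\zeta p^+=O(1/x)$. They also give $\partial_E\zeta'=O(r)$ and $\partial_Ep'=O(r/x)$. By (3), $|(p^+)'|\le C|\mathcal E|r/x$. So $p^+$ changes by $O(|\mathcal E|r_1)$ on this leg.

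Let $G=Q\wedge P$, and let

$$\mathcal A=-iGP-Q/r=e^{i\alpha}(1+2hI/\tilde u)$$

be the Lenz vector. At $r=r_1$ we have $E^+=O(\varepsilon^2r_1^{-3})$ and $x\asymp r_1^{3/2}$. Hence

$$E=\mathcal E(1+O(\varepsilon^2)),\qquad(\arg\mathcal A,G)=p^+(\mathbf x)+O(|\mathcal E|^{3/5}). \tag{21}$$

*The far region, $r\ge r_1$.* As long as $|E|\le2|\mathcal E|$ and $G$ is near $1$, we have $|P|\le2r_1^{-1/2}$ and

$$Q'=P+O(\varepsilon^2r^{-3}),\qquad P'=-Q/r^3+O(\varepsilon^2r^{-4}).$$

The radial momentum satisfies $P_r'\le-1/(2r^2)$, so $\int r^{-2}ds\le Cr_1^{-1/2}$. Moreover,

$$|E'|\le C\varepsilon^2r_1^{-5/2}r^{-2},\qquad|G'|+|\mathcal A'|\le Cr_1^{-1}r^{-2}.$$

It follows that (21) holds throughout the far region. Recall that $P_r^2=2E+2/r-G^2/r^2$.

If $\mathcal E>0$, then $P_r$ stays positive, $r\to\infty$, and $E$ has a positive limit.

If $\mathcal E<0$, then $1/r\ge c(P_r^2+|\mathcal E|)$ and $ds\le2r^2|dP_r|$. So the orbit comes back to $r=r_1$, with $P_r<0$, within time $C|\mathcal E|^{-3/2}$. When $P_r=0$ we have $r\asymp1/|\mathcal E|$. Since $|r'|\le Cr^{-1/2}$, this gives the matching lower bound on the time.

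*The incoming leg.* Repeat the first part with $\mathcal E^-$ and $p^-$, starting from (21). The orbit meets $\Pi$ transversally, so $\mathcal P$ is continuous. ∎

## 8. Symbolic dynamics: proof of (a)–(c)

### A hyperbolic cycle of parabolic orbits

By (16), choose $y_0=1+O(\varepsilon^2)$ with $\Omega(y_0)=2\pi/n$ for an integer $n\asymp\omega^{4/3}$. The exceptional intervals of Proposition 7 have total length $o(1/n)$. So we can choose $\theta_0$ such that all the points $\theta_0+2\pi j/n$ avoid them.

Consider complex balls of radius $\Lambda^{-C}$ around the points $(\theta_0+2\pi j/n,y_0)$. On these balls $b=|a|$ extends holomorphically. By (8), the harmonics $\pm1$ dominate $S-S_0$ there. Hence $S$ has two nondegenerate critical points in $\phi$, real over real points, with critical values $S_0\pm2\delta b+O^*(\delta^2)$.

By (4), (6) and (7), these critical points are true solutions, parabolic in both time directions. Their critical values generate symplectic maps $p^-\mapsto p^+$. As in (20), these maps are

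$$\Sigma_\pm(\theta,y)=\big(\theta+\Omega(y)+O^*(\delta),\ \ y\pm2\delta\,\partial_\theta b+O^*(\delta^2)\big).$$

**Lemma 9.** *Some composition of the maps $\Sigma_\pm$ has a real hyperbolic fixed point.*

*Proof.* Put $b_j(\theta)=b(\theta+2\pi j/n,y_0)$ for $0\le j<n$. In this proof, primes denote derivatives in $\theta$.

The function $\sum b_j^2$ is $2\pi/n$-periodic. It extends holomorphically to $|\operatorname{Im}\theta|<1$, where it is $O^*(1)$. So its first two derivatives are $O(e^{-cn})$ on the real axis. Consider

$$V_0=\sum_j\lambda_jb_j,\qquad\lambda_j=b_j(\theta_0)\big/\max_ib_i(\theta_0).$$

Then $V_0'(\theta_0)=O(e^{-cn})$, and by assertion 2 of Proposition 7,

$$V_0''(\theta_0)=-\sum_jb_j'(\theta_0)^2\big/\max_ib_i(\theta_0)+O(e^{-cn})\le-\Lambda^{-C}.$$

Take an integer $L$ comparable to a sufficiently large fixed power of $\Lambda$, and put $k_j=\lfloor L\lambda_j\rfloor$. Then $V=\sum(k_j/L)b_j$ has a critical point $\theta_1$, well inside our ball around $\theta_0$, with $V''(\theta_1)\le-\Lambda^{-C}$.

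Compose $2Ln$ of the maps $\Sigma_\pm$. Choose the signs so that those at positions congruent to $j$ modulo $n$ add up to $2k_j$. Put $y=y_0+\delta^{1/2}z$ with $|z|\le1$. Modulo $2\pi$ in $\theta$, the composition is

$$(\theta,z)\mapsto(\theta,z)+\delta^{1/2}\big(2Ln\,\Omega_y(y_0)\,z,\ 4LV'(\theta)\big)+O^*(\delta).$$

By Cauchy estimates this also holds in $C^2$.

The displayed vector field vanishes at $(\theta_1,0)$, and its Jacobian determinant there is at most $-\Lambda^{-C}$. So the composition has a real fixed point nearby, whose derivative $M$ satisfies $\det(M-1)<0$. Since $\det M=1$, this means $\operatorname{tr}M>2$. ∎

### Shadowing

Fix $g$ for the rest of this section; constants may now depend on it.

The cycle gives a periodic sequence of points $\mathbf x_j^0\in\Pi$, of some period $n_*$, with $s$ taken in $[0,T)$. They satisfy $\mathcal E^\pm=0$ and $p^+(\mathbf x_j^0)=p^-(\mathbf x^0_{j+1})$.

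Near $\mathbf x_j^0$, the functions $z_j=p^--p^-(\mathbf x_j^0)$, $\mathcal E^-$ and $\mathcal E^+$ are coordinates on $\Pi$. Indeed, $d\Delta\ne0$ by (7) and nondegeneracy. Also $p^-$ parametrizes the base points with $\Delta=0$, and $\partial_E\mathcal E^-=1$.

Let $M_j$ be the derivative of the $j$-th map of the cycle. By hyperbolicity, for every bounded sequence $(v_j)$ the equation

$$z_{j+1}=M_jz_j+v_j$$

has a unique bounded solution $z=\Gamma v$. The kernel of $\Gamma$ decays exponentially.

Consider the boxes $|z_j|\le\tau_0$, $|\mathcal E^-|\le2\tau$, $|\mathcal E^+|\le\tau$. Let $\mathbf x_j$ lie in the $j$-th box and have $\mathcal E^+<0$. Lemma 8 gives

$$v_j:=p^-(\mathcal P\mathbf x_j)-p^-(\mathbf x_{j+1}^0)-M_jz_j=O(\tau_0^2+\tau^{3/5}).$$

Choose $\tau_0$ and then $\tau$ so small that $\|\Gamma v\|\le\tau_0$, and that $s$ varies by less than $T/10$ in each box.

Let $n_j\ge n_0$ be arbitrary integers, with $n_0$ large. Put

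$$\Theta_j=s(\mathcal P\mathbf x_j)-s(\mathbf x_{j+1})-n_jT .$$

By Lemma 8, $\Theta_j<0$ when $\mathcal E_j^+=-\tau$. Also $\Theta_j>0$ when $\mathcal E_j^+=-\tau_j$, for some $\tau_j\in(0,\tau)$ depending only on $n_j$.

Restrict the $j$-th box to $\mathcal E_j^+\in[-\tau,-\tau_j]$. Define a self-map of the product of these boxes by

$$z\mapsto\Gamma v,\qquad\mathcal E_{j+1}^-\mapsto\mathcal E^-(\mathcal P\mathbf x_j),\qquad\mathcal E_j^+\mapsto\text{the point of }[-\tau,-\tau_j]\text{ nearest to }\mathcal E_j^+-\Theta_j .$$

This map is continuous in the product topology. By the Schauder–Tychonoff theorem it has a fixed point.

At the fixed point, the signs of $\Theta_j$ on the two faces force $\Theta_j=0$. So $\mathcal P\mathbf x_j$ and the translate of $\mathbf x_{j+1}$ by $n_jT$ have the same $s$, $p^-$ and $\mathcal E^-$. For fixed $s$, the map $(p,E)\mapsto(p^-,\mathcal E^-)$ is $C^1$-close to the identity, so the two points coincide.

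Thus **every sequence $n_j\ge n_0$ is realized by a solution**. Its successive crossings of $\Pi$ occur within $T/10$ of the times $s(\mathbf x_j^0)+k_jT$, where $k_0=0$ and $k_{j+1}-k_j=n_j$. All these solutions stay in $|q|\ge g^2/4$. For large $g$ this region lies in $|q|>R_0$ and contains no primary.

**Proof of (a).** Suppose $(n_j)$ is periodic, with period $l$ a multiple of $n_*$. The self-map then preserves $l$-periodic sequences of points, so we obtain a solution of period $2\pi\sum_{j<l}n_j$ in $t$.

Given a large $k$, choose such an $l$ with $l=k/(n_0+\frac12)+O(1)$. There are $\binom l{l/2+O(1)}$ words of length $l$ in the letters $n_0,n_0+1$ with sum $k$. Different words give different crossing times, hence different solutions. Their number is exponential in $k$, even modulo time shifts.

**Proof of (b).** By Lemma 8, all the solutions with $n_j\in\{n_0,n_0+1\}$ lie in one compact set. The closure of their states at times $t\in2\pi\mathbb Z$ is compact and invariant.

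At the first place where two words differ, the crossing times differ by an amount between $T/2$ and $2T$. The two solutions are then a uniform distance apart. So the entropy is at least $\log2/(n_0+1)$.

**Proof of (c).** By Lemma 8, a bounded tail of $(n_j)$ gives bounded motion, and an unbounded tail gives oscillatory motion.

We may also cut the sequence between $j$ and $j+1$. To do so, prescribe $\mathcal E_j^+=\mathcal E^-_{j+1}\in\{0,\tau\}$, drop $\Theta_j$, and use $p^+(\mathbf x_j)$ in place of $p^-(\mathcal P\mathbf x_j)$ in $v_j$. The fixed point argument is unchanged.

The future of $\mathbf x_j$ and the past of $\mathbf x_{j+1}$ are then parabolic or hyperbolic, as prescribed. Using zero, one or two cuts gives all sixteen combinations. ∎

## 9. Unbounded diffusion: proof of (d)

A drifting orbit may have to enter the exceptional intervals, where no parabolic connection need exist. We cross them with a small negative energy.

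A *germ* is a path in $\Pi$ with $\mathcal E^+=0$ at one endpoint $\mathbf x_0$ and $\mathcal E^+<0$ elsewhere. Its *label* is $p_0=p^+(\mathbf x_0)$. Its angular momentum is $G_0=gI^+(\mathbf x_0)$.

Call the germ *regular* if the maximum of $g^{-2}|\Delta|$ over $\{p^-=p_0\}\subset\Pi$ is at least $e^{-G_0^3/2}$. Expressed in the original variables, the section, the half-orbits and these notions do not depend on the choice of $g$ near $G_0$.

Suppose $|y(p_0)-1|\le2\omega^{-1/2}$. By (17), $|a(p_0)|\ge1/(2\Lambda)$ implies that the germ is regular. Conversely, a regular germ has $\omega\delta|a(p_0)|\ge\delta^{1.6}$.

**Lemma 10.** *Take a regular germ with label $p_0=(\theta_0,y_0)$, where $|y_0-1|\le\omega^{-1/2}$. Then some iterate of $\mathcal P$ maps a compact subpath onto a regular germ whose label has action*

$$y_0+\delta/\Lambda\le y\le y_0+O^*(\delta).$$

*At all intermediate crossings, $y(p^\pm)=y_0+O^*(\delta)$.*

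*Proof.* Put $\Omega=\Omega(y_0)$ and $p_j=(\theta_0+j\Omega,y_0)$. Call $j$ *good* if $|a(p_j)|\ge1/\Lambda$, and *bad* otherwise. By Proposition 7, only $O(\omega^{0.63})$ indices $j\le4\pi/\Omega$ are bad. Choose $n\in[2\pi/\Omega,4\pi/\Omega]$ such that $n-1$ and $n$ are good.

*Choice of energy.* Let $A_j=2\omega\delta|a(p_j)|$. There is $\tau\in[\delta^{1.9},\delta^{1.8}]$ such that no $A_j$ with $j\le n$ lies in $[\tau\omega^{-2},\tau\omega^2]$. Indeed, $\log\tau$ ranges over an interval of length $\omega/30$. Only bad indices exclude any of it, and each excludes length at most $4\log\omega$.

Call $j$ *strong* if $A_j>\tau\omega^2$, and *weak* otherwise. The index $0$ and all good indices are strong.

*Choice of subpaths.* Number the successive returns of the germ $0,1,\dots,n-1$. We shall keep $|\mathcal E^\pm|\le C\omega\tau$ on the retained subpaths. Each excursion then changes the label by $O^*(\delta^{1.08})$, by Lemma 8. By (16) and (18), at return $j$ we have $p^-=p_j+O^*(\delta)$. So (17) reads

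$$\mathcal E^+=\mathcal E^-+(1+o(1))A_j\sin\big(\xi+\arg a(p_j)\big)+O^*(\delta^2). \tag{22}$$

We show inductively that at each strong return $\xi$ runs through many periods along the path. For $j=0$, shorten the germ so that $|\mathcal E^+|\le\tau$. The return time tends to infinity at its endpoint, which gives the claim.

At a strong return, choose a subpath on which $\xi+\arg a(p_j)$ runs through $[-\frac\pi2,\frac\pi2]$ or through $[\frac\pi2,\frac{3\pi}2]$, modulo $2\pi$. Both choices are available. By (22), $\mathcal E^+$ takes all values in $[-A_j/2,A_j/2]$ on this subpath.

If $j=n-1$, restrict further to a germ on which $|\mathcal E^+|\le\tau$. It is regular because $n$ is good. If $j<n-1$, restrict to a subpath on which $\mathcal E^+$ runs from $-\omega\tau$ to $-\tau$ and stays between these values. On it $s$ varies by at most $T$.

Through the weak returns that follow, keep the whole path. Each step multiplies $\mathcal E^+$ by $1+O(\varepsilon^2)$ and adds $O(\tau\omega^{-2})$. There are only $O(\varepsilon^{-2})$ steps, so at each point of the path $\mathcal E^+$ is preserved up to a bounded factor.

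Every excursion up to the next strong return therefore takes time $\asymp\tau^{-3/2}$ at one end of the path, and $O((\omega\tau)^{-3/2})$ at the other. So $\xi$ again runs through many periods. This completes the induction.

*The gain.* At a good index, (22) forces

$$e^{i\xi}=\pm\overline{a(p_j)}/|a(p_j)|+O^*(\delta^{0.8}).$$

The sign is determined by our choice of half period. We choose it so that the main term of (19) is nonnegative. The total change of $y$ is then at least $2\delta\,\Xi-O^*(\delta^{1.08})$, where

$$\Xi=\sum_{j<n,\ \rm good}\big|\partial_\theta|a|(p_j)\big|-\sum_{j<n,\ \rm bad}|\partial_\theta a(p_j)| .$$

It remains to show that $\Xi\ge1/\Lambda$. If no index is bad, this follows from assertion 2 of Proposition 7, since $n\gg\omega^{0.9}$.

Suppose some index is bad. Then $\min|a|\le m/2$, so $B=|a|^2$ has total variation at least $\frac32m^2$ around the circle. Assertion 3 gives $|B_{\theta\theta}|\le C\omega^{1.26}m^2$, while $\Omega\asymp\omega^{-4/3}$. Comparing the Riemann sum with the integral, we get

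$$\Omega\sum_{j<n}|B_\theta(p_j)|\ge m^2 .$$

At good indices $|B_\theta|\le2m\big|\partial_\theta|a|\big|$. At bad indices $|B_\theta|\le2m|\partial_\theta a|$, and assertions 1 and 3 give $\sum_{\rm bad}|\partial_\theta a|\le C\omega^{1.26}m$. Hence

$$\Xi\ge m\big(c\,\omega^{4/3}-C\omega^{1.26}\big)\ge m\ge1/\Lambda .\qquad∎$$

**Proof of (d).** Regular germs exist with arbitrarily large angular momentum. To obtain one, take a forward parabolic orbit whose label avoids the exceptional intervals, and lower $E$ at its point on $\Pi$.

Given a regular germ, choose $g=G_0$. Its label then has $y=1+O(\varepsilon)$. Apply Lemma 10 repeatedly until $y$ first exceeds $1+\frac12\omega^{-1/2}$. This takes finitely many steps. Since $\varepsilon\ll\omega^{-1/2}$, the resulting regular germ has angular momentum at least $g+\frac13g^{-1/2}$. By Lemma 8, the orbits involved satisfy $G\ge g/2$ and $|q|\ge g^2/4$ during this stage.

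Now take the new angular momentum as the value of $g$, and repeat. The successive values of $g$ tend to infinity. The chosen subpaths correspond to nested nonempty compact parameter intervals of the first germ. A point in their intersection gives a solution that exists for all future time, stays in $|q|>R_0$, and has $G(t)\to+\infty$.

This completes the proof of Theorem 2, and hence of Theorem 1. ∎

## References

[A] S. Angenent, *A variational interpretation of Melnikov's function and exponentially small separatrix splitting*, in Symplectic Geometry, LMS Lecture Note Series 192 (1993).

[AN] S. Agmon, L. Nirenberg, *Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space*, Comm. Pure Appl. Math. 20 (1967).

[BG] G. Benettin, A. Giorgilli, *On the Hamiltonian interpolation of near-to-the-identity symplectic mappings with application to symplectic integration algorithms*, J. Stat. Phys. 74 (1994).

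[BOV] V. Barutello, R. Ortega, G. Verzini, *Regularized variational principles for the perturbed Kepler problem*, Adv. Math. 383 (2021).

[CY] K.-C. Chen, G. Yu, *Marchal-type lemmas for the restricted (N+1)-body problem with their applications*, arXiv:2610.22849.

[DKRS] A. Delshams, V. Kaloshin, A. de la Rosa, T. M. Seara, *Global instability in the restricted planar elliptic three body problem*, Comm. Math. Phys. 366 (2019).

[FW] U. Frauenfelder, J. Weber, *Towards a Floer theory for Mars*, I and II, arXiv:2606.01749 and arXiv:2606.15511.

[GMS] M. Guardia, P. Martín, T. M. Seara, *Oscillatory motions for the restricted planar circular three body problem*, Invent. Math. 203 (2016).

[GMSS] M. Guardia, P. Martín, L. Sabbagh, T. M. Seara, *Oscillatory orbits in the restricted elliptic planar three body problem*, Discrete Contin. Dyn. Syst. 37 (2017).

[GPS] M. Guardia, J. Paradela, T. M. Seara, *A degenerate Arnold diffusion mechanism in the restricted 3-body problem*, arXiv:2302.06973.

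[GV] V. Gelfreich, A. Vieiro, *On exponentially accurate approximation of a near the identity map by an autonomous flow*, arXiv:2411.03188, and *Nekhoroshev theory and discrete averaging*, arXiv:2411.02190.

[LS] J. Llibre, C. Simó, *Oscillatory solutions in the planar restricted three-body problem*, Math. Ann. 248 (1980).

[M] J. Moser, *Stable and Random Motions in Dynamical Systems*, Princeton University Press, 1973.

[N] A. I. Neishtadt, *The separation of motions in systems with rapidly rotating phase*, J. Appl. Math. Mech. 48 (1984).

[Z] L. Zhao, *Generalized periodic orbits of the time-periodically forced Kepler problem accumulating at the center and of circular and elliptic restricted three-body problems*, arXiv:2010.15253.
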